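# Hadamard states for linearized gravity and Yang–Mills fields on all globally hyperbolic backgrounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that linearized gravity has a positive, exactly gauge-invariant Hadamard state on every globally hyperbolic Einstein spacetime. No assumption is made on topology, symmetry, analyticity or behaviour at infinity. The same holds for Yang–Mills and Einstein–Yang–Mills–Higgs fields linearized about any solution. These results follow from a sharp criterion: a linear gauge theory of finite type has a Hadamard state if and only if the negative index of its fibre metric equals the number of gauge parameters. The state can be chosen pure and compatible with the exact Ward identities. If there are local degrees of freedom, it can also be chosen to have the Reeh–Schlieder property for all open regions at once. This last statement includes the Klein–Gordon field.

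## 1. Introduction

### 1.1 Previous results

Fewster and Strohmaier [FS], building on [DH, IS], construct Hadamard states for formally self-adjoint normally hyperbolic operators on bundles with a *positive definite* metric. They repair positivity by adding a dominating smooth kernel. In a gauge theory the fibre metric is indefinite, and a general smooth correction destroys gauge invariance. For gravity one cannot deform the background either, since it must solve Einstein's equations. The best previous results are as follows.

* **Gravity.** Gérard, Murro and Wrochna [GMuW] obtained positivity and gauge invariance modulo smooth errors, assuming analyticity and bounded geometry. Gérard [G] proved existence in dimension four for compact Cauchy surfaces. Gérard, Molodyk and Wrochna [GMoW] proved it for asymptotically flat vacuum metrics on $\mathbb R^4$. The general case is stated as an open problem in [CMSS] (November 2026).
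* **Yang–Mills.** Existence is known for Maxwell fields [MS] and for flat background connections [CMSS]. It is also known for certain non-flat backgrounds when the Cauchy surface is $\mathbb R^3$, or compact and parallelizable [GW1]. Two-point functions obeying the Ward identities of BRST perturbation theory were known under restrictions on the background [Ho, WZ].
* **Reeh–Schlieder.** Hadamard states that are cyclic for every open region are known in stationary and analytic settings [St, SVW, GW2]. On general spacetimes, Sanders [Sa] obtained scalar Hadamard states that are cyclic for one prescribed region. He also obtained states that are cyclic for all regions but need not be Hadamard. To my knowledge, the existence of a state with both properties was open even for the scalar field.

### 1.2 Setting

Let $(M,g)$ be a connected globally hyperbolic spacetime of dimension $n\ge2$ and signature $(-,+,\dots,+)$. Let $\mathcal N^\pm$ be the null covectors that are positive, respectively negative, on future timelike vectors, and put $\mathcal N=\mathcal N^+\cup\mathcal N^-$.

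Let $V_0,V_1$ be real vector bundles with nondegenerate symmetric fibre metrics. Write
$$r=\operatorname{rank}V_0,\qquad (m_+,m_-)=\text{signature of }V_1 .$$
We use complexified sections. Both the fibre metric and its integral over $M$ are written $(\cdot|\cdot)$ and are antilinear on the left. Formal adjoints are denoted by $*$.

A *gauge theory of finite type* consists of a real differential operator $P=P^*$ on $V_1$ and a real first-order operator $K$ from $V_0$ to $V_1$, with principal symbol $i\gamma(\xi)$, such that:

* **(A1)** $PK=0$, and $D_0=K^*K$ and $D_1=P+KK^*$ are normally hyperbolic, with principal symbol $g^{-1}(\xi,\xi)$.
* **(A2)** $\gamma(\zeta)$ is injective for every nonzero *complex* covector $\zeta$.

Condition (A1) is the usual framework [HS, GW1]. The case $V_0=0$ is allowed.

For $\xi\in\mathcal N$ we have $\gamma(\xi)^*\gamma(\xi)=0$. So $\operatorname{Ran}\gamma(\xi)$ is isotropic of dimension $r$, and
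$$\text{the metric on }\operatorname{Ker}\gamma(\xi)^*\text{ has radical }\operatorname{Ran}\gamma(\xi)\text{ and signature }(m_+-r,\;m_--r).\tag{1}$$
In particular $m_\pm\ge r$.

Let $G_j=G_{j,\rm ret}-G_{j,\rm adv}$ be the causal propagator of $D_j$, and let
$$\mathcal T=\{f\in C_c^\infty(M;V_1):K^*f=0\}.$$
The algebra of observables $\mathcal A$ is generated by elements $\Phi(f)$, linear in $f\in\mathcal T$, subject to
$$\Phi(f)^*=\Phi(\bar f),\qquad \Phi(Pu)=0\ \ (u\in C_c^\infty),\qquad [\Phi(f)^*,\Phi(f')]=-(f|iG_1f').$$

A *Hadamard system* consists of continuous operators $\lambda_j^\pm:C_c^\infty(M;V_j)\to C^\infty(M;V_j)$, $j=0,1$, such that:

* **(H1)** $D_j\lambda_j^\pm=\lambda_j^\pm D_j=0$, $\ (\lambda_j^\pm)^*=\lambda_j^\pm$ and $\overline{\lambda_j^+}=\lambda_j^-$;
* **(H2)** $\lambda_j^+-\lambda_j^-=iG_j$;
* **(H3)** $\mathrm{WF}'(\lambda_j^\pm)=\mathrm{WF}'(G_j)\cap(\mathcal N^\pm\times\mathcal N^\pm)$;
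* **(H4)** $\lambda_1^\pm K=K\lambda_0^\pm$ (the Ward identity);
* **(H5)** $(f|\lambda_1^\pm f)\ge0$ for all $f\in\mathcal T$.

By (H4) and (H1), $(f|\lambda_1^\pm Kv)=(f|\lambda_1^\pm Pu)=0$ for $f\in\mathcal T$ and all test sections $u,v$. Hence
$$\omega(\Phi(f)^*\Phi(f'))=(f|\lambda_1^-f')$$
defines a quasifree state on $\mathcal A$. These conditions imply all those required of a Hadamard state in [G, GMoW].

Purity of $\omega$ refers to the associated Weyl algebra. We call $\omega$ *Reeh–Schlieder* if its GNS vector is cyclic for the observables of every nonempty open set.

### 1.3 Results

**Theorem 1.** *For a gauge theory of finite type the following are equivalent.*

1. *$m_-=r$.*
2. *There is a Hadamard system.*
3. *$\mathcal A$ has a state with $\omega(\Phi(f)^*\Phi(f'))=(f|wf')$ on $\mathcal T$, for some distribution kernel $w$ with $\mathrm{WF}'(w)\subset\mathcal N^-\times\mathcal N^-$.*

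*When these hold, the Hadamard system can be chosen so that its state is pure. If also $m_+>r$, it can be chosen so that its state is both pure and Reeh–Schlieder.*

**Theorem 2.** *Each of the following theories has a Hadamard system whose state is pure and Reeh–Schlieder, on every connected globally hyperbolic background.*

* *(a) Gravity linearized about any solution of $\mathrm{Ric}=\Lambda g$, for $n\ge4$.*
* *(b) Yang–Mills theory with compact structure group, linearized about any solution on any principal bundle, for $n\geq 3$.*
* *(c) The minimally coupled Einstein–Yang–Mills–Higgs system with compact structure group and any invariant potential, linearized about any solution, for $n\ge4$.*
* *(d) Any real formally self-adjoint normally hyperbolic operator on a nonzero positive definite bundle.*

*Proof of Theorem 2 from Theorem 1.* (a) Take $V_0=T^*M$ and $V_1=S^2T^*M$, with
$$(h|h')=\tfrac12\big(\bar h_{ab}h'^{ab}-\tfrac12\operatorname{tr}\bar h\,\operatorname{tr}h'\big),\qquad (KX)_{ab}=\nabla_aX_b+\nabla_bX_a .$$
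Let $P$ be twice the linearization of $\mathrm{Ric}-\Lambda g$. Then $(K^*h)_b=-\nabla^a(h_{ab}-\frac12g_{ab}\operatorname{tr}h)$, and (A1) is the de Donder reduction [FH, HS].

Condition (A2) holds because the symmetric product of two nonzero complex covectors is nonzero. The components $h_{0i}$ in an orthonormal frame give $n-1$ negative directions, and the trace gives one more. Thus $m_-=n=r$ and $m_+-r=n(n-3)/2>0$.

(b) Let $V_0$ be the adjoint bundle with a positive invariant metric. Take $V_1=T^*M\otimes V_0$ and $K=d_A$. The operator $P$ is $d_A^*d_A$ plus a term of order zero, and $\gamma(\zeta)v=\zeta\otimes v$. So (A1) and (A2) hold, $m_-=r$, and $m_+=(n-1)r$.

(c) Take the direct sums of the bundles in (a) and (b), and add the positive definite Higgs bundle to $V_1$. Normalize the metrics by the coupling constants. Let $-P$ be the Hessian of the action at the solution $(g,A,\phi)$, and put
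$$K(X,v)=(\mathcal L_Xg,\ d_Av+\iota_XF_A,\ \iota_Xd_A\phi-v\cdot\phi).$$
Then $P=P^*$, and $PK=0$ by invariance of the action. The couplings between different fields have order at most one in $P$ and order zero in $K$. The principal symbols are therefore direct sums of those in (a), in (b), and of a wave operator. All the hypotheses follow.

(d) Take $V_0=0$. ∎

For $V_0=0$, Theorem 1 also shows that the positivity assumption in [FS] is necessary. In general, the Feynman propagators $G_{j,\rm F}=G_{j,\rm adv}+i\lambda_j^-$ satisfy $G_{1,\rm F}K=KG_{0,\rm F}$, and $G_{1,\rm F}$ satisfies both positivity conditions of [FS] on $\mathcal T$.

We do not claim invariance of the states under isometries. Reducible and fermionic gauge theories are not treated.

### 1.4 Method

The constructions in [G, GMoW, MS, CMSS] fix the gauge completely, which requires global control of an elliptic problem on the Cauchy surface. We fix the gauge only modulo smoothing operators, and remove the resulting errors in two steps.

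First, the error in the Ward identity is removed by solving the constraint equations with *no growth condition at infinity*. Second, the error in positivity is dominated as in [FS], and the dominating form is then *minimized along gauge orbits*. This makes it gauge invariant, while it remains smooth and still dominates.

Sections 2–6 prove $1\Rightarrow2$. The implication $2\Rightarrow3$ is immediate, and Section 7 proves $3\Rightarrow1$. Sections 8 and 9 prove the Reeh–Schlieder property and purity.

## 2. Cauchy data

We use the standard theory of the Cauchy problem [BGP]. By [BS] we may write $M=\mathbb R\times\Sigma$ and $g=-\beta^2dt^2+h_t$, where all slices are Cauchy surfaces and $\Sigma$ is connected.

Each $D_j$ equals $-\operatorname{tr}_g\nabla^2$ plus a potential for a unique connection $\nabla$. This connection is real and metric. Identify fibres along the $t$-lines by parallel transport. Put
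$$\rho_j u=(u,\beta^{-1}\partial_tu)|_{t=0},\qquad E_j=C_c^\infty(\Sigma;V_j\oplus V_j),$$
and let $U_jF$ be the solution of $D_ju=0$ with data $F$. The conserved Hermitian form on data is
$$q(F,F')=\int_\Sigma q_x(F,F')\,d\mathrm{vol}_{h_0},\qquad q_x(F,F')=-i\big[(F_0|F_1')-(F_1|F_0')\big].$$
Adjoints with respect to $q$ are denoted by $\dagger$. The map $\rho_jG_j:C_c^\infty(M;V_j)\to E_j$ is onto, with kernel $D_jC_c^\infty$. Green's formula gives
$$(f|iU_jF)=q(\rho_jG_jf,F).\tag{2}$$

Let $\kappa=\rho_1KU_0$. This is a real differential operator on $\Sigma$. From $D_1K=KD_0$ and (2) we get
$$G_1K=KG_0,\qquad KU_0=U_1\kappa,\qquad K^*U_1=U_0\kappa^\dagger,\qquad\kappa^\dagger\kappa=0.\tag{3}$$
Define the constrained data and the pure gauge data by
$$Z=\{F\in E_1:\kappa^\dagger F=0\},\qquad N=\kappa E_0\subset Z .$$
Then $q(Z,N)=0$ and $\rho_1G_1\mathcal T\subset Z$.

Conversely, fix a smooth function $\theta(t)$ equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$. For $F\in Z$, the solution $u=U_1F$ satisfies $K^*u=0$ and $Pu=0$. Hence
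$$f_F:=[P,\theta]u=P(\theta u)=D_1(\theta u)-K[K^*,\theta]u$$
lies in $\mathcal T$. The section $[K^*,\theta]u$ has compact support, and $G_1D_1(\theta u)=u$. Therefore
$$\rho_1G_1f_F\in F+N .\tag{4}$$
In particular $\mathcal T$ maps onto $Z/N$.

### Operators and symbols

Let $\Psi^m$ denote the properly supported classical pseudodifferential operators on Cauchy data whose $(i,j)$ block has order $m+i-j$, for $i,j\in\{0,1\}$. Principal symbols $\sigma$ are taken with these weights. Locally, $\Psi^m$ maps $\mathcal H^s=H^{s+1/2}\oplus H^{s-1/2}$ to $\mathcal H^{s-m}$. The class $\Psi^m$ is preserved by $\dagger$.

We write $\equiv$ for equality modulo $\Psi^{-\infty}$. A *smoothing* operator is any operator with smooth kernel; it need not be properly supported.

For $0\ne k\in T_x^*\Sigma$, put
$$\xi_\pm=\pm\beta|k|\,dt+k\in\mathcal N^\pm,\qquad \iota_\pm v=(v,\pm i|k|v).$$
The fibre of Cauchy data is the direct sum $\iota_+V_j\oplus\iota_-V_j$. We have $\kappa\in\Psi^1$, and direct calculation gives
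$$\begin{gathered}q_x(\iota_\pm v,\iota_\pm v')=\pm2|k|(v|v'),\qquad q_x(\iota_+v,\iota_-v')=0,\\ \sigma(\kappa)\iota_\pm=i\,\iota_\pm\gamma(\xi_\pm),\qquad\sigma(\kappa^\dagger)\iota_\pm=-i\,\iota_\pm\gamma(\xi_\pm)^* .\end{gathered}\tag{5}$$
Thus $\sigma(\kappa)$ is injective. Fix a left parametrix $B\in\Psi^{-1}$, so that $B\kappa\equiv1$, and put
$$T=1-\kappa B .$$

## 3. Smooth forms and gauge-invariant domination

A sesquilinear form on test sections is *smooth* if it has a smooth kernel. Equivalently, it equals $q(\cdot,S\,\cdot)$ with $S$ smoothing. The *conjugate* of a form $s$ is $(F,F')\mapsto\overline{s(\bar F,\bar F')}$, and $s$ is *real* if it equals its conjugate. The form $q(\cdot,S\,\cdot)$ is real exactly when $\bar S=-S$.

Call a set of test sections *$\mathcal E'$-bounded* if it has supports in one compact set and is bounded in some Sobolev norm, possibly of negative order. Then:
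$$\text{a form is smooth if and only if it is bounded on products of }\mathcal E'\text{-bounded sets.}\tag{6}$$
Indeed, such a form is continuous, and testing it on localized plane waves shows that its localized kernel has rapidly decreasing Fourier transform. The converse is clear.

By Grothendieck's theorem [SW, III.6.4], every smooth form has an expansion
$$s(F,F')=\sum_l t_l\,q(F,\varphi_l)\,q(\psi_l,F'),\tag{7}$$
where $t_l\ge0$, $\sum t_l<\infty$, and $\varphi_l,\psi_l\to0$ in $C^\infty$. Conversely, every such series is a smooth form.

A *smooth seminorm* is a seminorm $p$ whose square is the quadratic form of a nonnegative smooth form. We write $p^2$ for that form. Part (a) below is the domination argument of [FS].

**Lemma 3.** *Let $s$ be a smooth form on $E_1$.*

* *(a) There is a smooth seminorm $p$ with $|s(F,F')|\le p(F)p(F')$.*
* *(b) If $s$ is Hermitian on $N\times N$, then some Hermitian smooth form agrees with $s$ on $E_1\times N$.*
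* *(c) Let $\ell$ be a Hermitian form on $Z$ with $\ell(Z,N)=0$ and $\ell(F,F)\ge-|s(F,F)|$. Then there is a real nonnegative smooth form $s'$ with $s'(E_1,N)=0$ and $\ell+s'\ge0$ on $Z$.*

*Proof.* (a) In (7), take $p(F)^2=\sum t_l\big(|q(\varphi_l,F)|^2+|q(\psi_l,F)|^2\big)$ and apply Cauchy–Schwarz.

For (b) and (c), let $\mathfrak h$ be the Hausdorff completion of $(E_1,p)$. Let $\Pi$ be the orthogonal projection of $\mathfrak h$ onto the closure of $N$. By (6), every bounded form on $\mathfrak h$ gives a smooth form on $E_1$.

(b) Extend $s$ to $\mathfrak h$ by continuity, and take the form
$$s(F,\Pi F')+\overline{s(F',\Pi F)}-s(\Pi F,\Pi F').$$
It is bounded and Hermitian. For $F'\in N$ its last two terms cancel.

(c) For $F\in Z$ and $H\in N$ we have
$$\ell(F,F)=\ell(F+H,F+H)\ge-p(F+H)^2 .$$
Optimizing over $H$ gives $\ell(F,F)\ge-\|(1-\Pi)F\|^2_{\mathfrak h}$. The form $\langle F,(1-\Pi)F'\rangle_{\mathfrak h}$ is smooth and nonnegative, and it vanishes for $F'\in N$. Let $s'$ be the sum of this form and its conjugate. ∎

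The minimization in (c) is the shorting of a positive operator, due to Kreĭn and Anderson–Trapp [AT].

## 4. The construction modulo smooth errors

### 4.1 Frequency splitting

The next proposition is the familiar decoupling of frequencies; compare [Ta, GMuW]. We include the proof because no uniformity at infinity is available.

**Proposition 4.** *There are $a_j\in\Psi^0$ with $a_j^\dagger=a_j$ and $\bar a_j=-a_j$ such that, with $c_j^\pm=\frac12(1\pm a_j)$:*

* *(i) $a_j^2\equiv1$ and $\sigma(a_j)\iota_\pm=\pm\iota_\pm$;*
* *(ii) $a_1\kappa\equiv\kappa a_0$;*
* *(iii) $\mathrm{WF}(U_jc_j^\pm F)\subset\mathcal N^\pm$ for all $F\in\mathcal E'$.*

*Proof.* In terms of the data $\psi(t)$ at time $t$, the equation $D_ju=0$ reads $\partial_t\psi=iH(t)\psi$. Here $H\in\Psi^1$ and $\sigma(H)\iota_\pm=\pm\beta|k|\iota_\pm$. For a smooth family $X(t)$ of operators between two such systems, put
$$\mathcal DX=\partial_tX-i(HX-XH).$$
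This is a derivation. It commutes with $\dagger$, taken at time $t$, because $q$ is conserved. Also $\mathcal D\kappa=0$, where $\kappa(t)$ is defined at each time as in Section 2.

*Construction.* We construct $\pi(t)\in\Psi^0$ with $\pi^2\equiv\pi$ and $\mathcal D\pi\equiv0$, whose symbol is the projection onto $\iota_+V_j$ along $\iota_-V_j$. Suppose that
$$e=\pi^2-\pi\in\Psi^{-l},\qquad d=\mathcal D\pi\in\Psi^{1-l}.$$
Any quantization of the symbol satisfies this with $l=1$.

Replacing $\pi$ by $3\pi^2-2\pi^3$ improves the first condition to $e\in\Psi^{-l-1}$ and preserves the second. Then $d\pi+\pi d-d=\mathcal De\in\Psi^{-l}$. So $\sigma(d)$ is off-diagonal for the splitting $\iota_+V_j\oplus\iota_-V_j$.

The eigenvalues of $\sigma(H)$ are distinct. Hence there is $x\in\Psi^{-l}$ with off-diagonal symbol and $i[\sigma(H),\sigma(x)]=\sigma(d)$. Now $\pi+x$ satisfies both conditions with $l+1$ in place of $l$. Both corrections lie in $\Psi^{-l}$, so asymptotic summation gives $\pi$.

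*Uniqueness.* Let $\pi,\pi'$ be such families for two systems, and suppose $\mathcal DX\equiv0$. Then $Y=(1-\pi')X\pi$ satisfies $\mathcal DY\equiv0$. If $Y\in\Psi^m$, the leading symbol of this equation gives $2\beta|k|\sigma(Y)=0$, so $Y\in\Psi^{m-1}$. Thus $Y\equiv0$. Likewise $\pi'X(1-\pi)\equiv0$, and so $\pi'X\equiv X\pi$.

Taking $X=1$ shows that $\pi^\dagger\equiv\pi\equiv1-\bar\pi$. We can therefore symmetrize $2\pi(0)-1$, changing it only by $\Psi^{-\infty}$, to obtain $a_j$ with the stated symmetries and with (i). Taking $X=\kappa$ gives (ii).

*Wavefront set.* Let $u=U_jc_j^+F$, with data $\psi(t)$. Then $(1-\pi)\psi$ solves the system with smooth source and smooth initial data, so it is smooth. Its first component is obtained from $u$ by an operator with principal symbol $\frac12(1-\tau/(\beta|k|))$, where $\tau$ is dual to $t$.

This operator is microlocally pseudodifferential away from $k=0$ [Hö, Theorem 18.1.35], and it is elliptic on $\mathcal N^-$. Since $\mathrm{WF}(u)\subset\mathcal N$, we get $\mathrm{WF}(u)\subset\mathcal N^+$. The other sign follows by conjugation. ∎

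**Corollary 5.** *Suppose $a-a_j$ is smoothing, $a^\dagger=a$ and $\bar a=-a$. Then*
$$\lambda_j^\pm=\tfrac i2\,U_j(a\pm1)\rho_jG_j\tag{8}$$
*satisfies (H1)–(H3), and*
$$(f|\lambda_j^\pm f')=\tfrac12q\big(\rho_jG_jf,(a\pm1)\rho_jG_jf'\big).$$

*Proof.* The last formula, (H1) and (H2) follow from (2).

Let $Q$ be a properly supported pseudodifferential operator on $M$ with microsupport disjoint from $\mathcal N^\pm$. By (iii), $Q\lambda_j^\pm$ maps $\mathcal E'$ into $C^\infty$. By the closed graph theorem it is smoothing. Together with Hermiticity, this gives
$$\mathrm{WF}'(\lambda_j^\pm)\subset(\mathcal N^\pm\cup0)\times(\mathcal N^\pm\cup0).$$
The two wavefront sets are thus disjoint, so by (H2) their union is $\mathrm{WF}'(G_j)$. The latter lies in $\mathcal N\times\mathcal N$ [DH, IS]. This proves (H3). ∎

### 4.2 Positivity

From now on $c^\pm$ means $c_1^\pm$.

**Proposition 6.** *If $m_-=r$, there are Hermitian smooth forms $s^\pm$ such that*
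$$\pm q(F,c^\pm F)\ge s^\pm(F,F)\qquad(F\in Z).$$

*Proof.* By (5),
$$q_x(F,\sigma(a_1)F)=2|k|\big[(v_+|v_+)+(v_-|v_-)\big]\quad\text{for }F=\iota_+v_++\iota_-v_- .$$
By (1), this form is nonnegative on $\operatorname{Ker}\sigma(\kappa^\dagger)$, with null space $\operatorname{Ran}\sigma(\kappa)$. Since $\sigma(B)\sigma(\kappa)=1$, it is positive definite on $\operatorname{Ker}\sigma(\kappa^\dagger)\cap\operatorname{Ker}\sigma(B)$.

Choose $\dagger$-self-adjoint operators $J\in\Psi^2$ and $J'\in\Psi^{-2}$ on $E_0$ for which $q_x(\cdot,\sigma(J)\cdot)$ and $q_x(\cdot,\sigma(J')\cdot)$ are positive definite. For a positive function $\varphi\in C^\infty(\Sigma)$, put
$$\Xi=a_1+B^\dagger\varphi J\varphi B+\kappa\,\varphi J'\varphi\,\kappa^\dagger\in\Psi^0 .$$
In finite dimensions, a Hermitian form that is positive definite on the null space of a nonnegative form becomes positive definite after adding a large multiple of the latter. The cosphere bundle is compact over compact sets. So if $\varphi$ is large enough and grows fast enough, $q_x(\cdot,\sigma(\Xi)\cdot)$ is positive definite everywhere.

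It follows that
$$q(F,\Xi F)=\|AF\|_{L^2}^2+\text{a smooth form}\tag{9}$$
for a properly supported operator $A$, where $L^2$ refers to an auxiliary positive fibre metric. To see this, choose an elliptic $A_0$ with $|\sigma(A_0)F|^2=q_x(F,\sigma(\Xi)F)$. Modulo a smooth form, the left side of (9) equals $\langle A_0F,(1+R)A_0F\rangle_{L^2}$ with $R$ self-adjoint of order $-1$. Take $A=(1+R)^{1/2}A_0$, with the square root defined by the asymptotic binomial series.

Now put $X=Tc^\pm$. Then $BX\equiv0$ and $\kappa^\dagger X=\kappa^\dagger c^\pm\equiv c_0^\pm\kappa^\dagger$. Expanding $T=1-\kappa B$, and using Proposition 4(i), (ii) and the adjoint of (ii), we obtain
$$X^\dagger\Xi X\equiv\pm c^\pm+\kappa Y+Y'\kappa^\dagger$$
for some properly supported operators $Y,Y'$. The last two terms contribute nothing to the quadratic form on $Z$. Apply (9) to $XF$. ∎

## 5. Solving the constraints

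### 5.1 Prolongation

The following use of the Nullstellensatz goes back to Smith [Sm]; see also [IMOT].

**Lemma 7.** *Near each point of $\Sigma$, in local coordinates, there are matrix differential operators $L,\Theta_i$ and smooth matrices $\Gamma_i,\varpi$ such that*
$$(\partial_i+\Gamma_i)L=\Theta_i\kappa\quad(1\le i\le n-1),\qquad\varpi L=1.\tag{10}$$
*Consequently, a solution of $\kappa w=0$ on a connected open set vanishes identically if it vanishes on a nonempty open subset.*

*Proof.* At the given point $x_0$, the $r\times r$ minors of $\gamma(\zeta)$ have no common complex zero except $0$. By the Nullstellensatz and Cramer's rule, there is $m\ge1$ such that
$$\zeta^\alpha\,\mathrm{id}=b_\alpha(\zeta)\gamma(\zeta)\qquad(|\alpha|=m+1),$$
where the $b_\alpha$ are homogeneous matrix polynomials of degree $m$.

So the linear map $b\mapsto b\gamma$, from degree $m$ to degree $m+1$, is onto at $x_0$. It is then onto at nearby points, and the $b_\alpha$ can be chosen smooth in $x$. Hence
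$$\partial^\alpha u=b_\alpha(x,\partial)Ku+(\text{terms of order}\le m\text{ in }u).$$

Apply this to $u=U_0w$, and let $Lw$ be the spacetime $m$-jet of $u$ along $\Sigma$. The equation $D_0u=0$ expresses $Lw$ as a differential operator applied to $w$. The equation $D_1Ku=0$ likewise expresses the jets of $Ku$ in terms of $\kappa w$. Since $w$ can be read off from the $1$-jet of $u$, we obtain (10).

A solution of $\kappa w=0$ is smooth, by ellipticity. The set where it vanishes to infinite order is closed. This set is also open, by (10) and uniqueness for ordinary differential equations. ∎

### 5.2 Solutions without growth conditions

Let $\mathfrak k=\{w\in E_0:\kappa w=0\}$. If $\Sigma$ is noncompact, then $\mathfrak k=0$ by Lemma 7. If $\Sigma$ is compact, then $\mathfrak k$ is finite dimensional by ellipticity.

**Lemma 8.** *On smooth sections with arbitrary support, the range of $\kappa^\dagger$ is*
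$$\mathfrak k^\perp=\{\psi\in C^\infty:q(\psi,\mathfrak k)=0\}.$$

*Proof.* We follow Malgrange's classical duality argument. By the closed range theorem for Fréchet spaces [SW, IV.7.7], it suffices to show that $\kappa\mathcal E'$ is weak-$*$ closed in $\mathcal E'$. By the Krein–Šmulian theorem [SW, IV.6.4], it suffices to check this on the polar of each neighbourhood of $0$ in $C^\infty$.

Each such polar is bounded in some Hilbert space $\mathcal H_C^s$ of sections supported in a compact set $C$. Closed balls in a Hilbert space are weakly compact. It therefore suffices to show that $\kappa\mathcal E'\cap\mathcal H^s_C$ is norm closed.

Let $\hat C$ be the union of $C$ with the relatively compact components of $\Sigma\setminus C$. This set is compact. Suppose $w\in\mathcal E'$ and $\kappa w\in\mathcal H^s_C$. Every other component of $\Sigma\setminus C$ contains a nonempty open set on which $w=0$. So $\operatorname{supp}w\subset\hat C$ by Lemma 7. Since $B\kappa\equiv1$, we get $w\in\mathcal H^{s+1}_{\hat C}$.

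On $\mathcal H^{s+1}_{\hat C}$ the parametrix gives
$$\|w\|_{s+1}\le c\,(\|\kappa w\|_s+\|w\|_s).$$
By Rellich's theorem, $\kappa:\mathcal H^{s+1}_{\hat C}\to\mathcal H^s_{\hat C}$ has closed range. Its intersection with $\mathcal H^s_C$ is $\kappa\mathcal E'\cap\mathcal H^s_C$. ∎

### 5.3 A projection onto the constraints

The next lemma is used only in Sections 7–9. Its proof constructs a solution operator of Bogovskiĭ type; compare [De, IMOT].

Call a linear map between spaces of test sections *regularizing* if it sends $\mathcal E'$-bounded sets to bounded subsets of $C_c^\infty$. Operators in $\Psi^{-\infty}$ are regularizing.

**Lemma 9.** *There is a linear projection $\Omega$ of $E_1$ onto $Z$ such that $\Omega-T^\dagger$ is regularizing on $E_1$, and $(\Omega-1)c^\pm$ is regularizing on $Z$.*

*Proof.* We first construct a linear right inverse $\mathfrak B:\kappa^\dagger E_1\to E_1$ of $\kappa^\dagger$ that preserves boundedness in $C_c^\infty$.

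*On a cube.* Put $d=n-1$. Let $Q=[0,1]^d$ be a coordinate cube near which (10) holds, and put $\delta_i=\partial_i-\Gamma_i^*$. Take adjoints in (10), using the Euclidean $L^2$ pairing on jets:
$$L^\dagger\delta_i=-\kappa^\dagger\Theta_i^\dagger,\qquad L^\dagger\varpi^\dagger=1.$$
Let $Y_i$ be the invertible matrix solution of $\delta_iY_i=0$ with $Y_i=1$ at $x_i=0$. Choose $\chi\in C_c^\infty(0,1)$ with integral $1$. On the space $C_Q^\infty$ of smooth vector functions supported in $Q$, define
$$A_iv=\chi(x_i)Y_i\int_0^1Y_i^{-1}v\,dx_i,\qquad I_iv=Y_i\int_0^{x_i}Y_i^{-1}(v-A_iv)\,dx_i .$$
These operators are continuous on $C_Q^\infty$, and $\delta_iI_i=1-A_i$. Hence
$$\sum_i\delta_iI_iA_{i-1}\cdots A_1=1-A,\qquad A=A_d\cdots A_1 .$$

Every variable is integrated in $A$. So $A$ has a smooth kernel, maps $L^2(Q)$ continuously into $C_Q^\infty$, and is compact on $L^2(Q)$. Let $\Pi$ be its Riesz projection at $1$. It has finite rank and range in $C_Q^\infty$.

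There is a bounded operator $R$ on $L^2(Q)$ with $(1-A)R=1-\Pi$. Since $R=1-\Pi+AR$, it is continuous on $C_Q^\infty$. Thus
$$\mathfrak b_Q=-\sum_i\Theta_i^\dagger I_iA_{i-1}\cdots A_1R\,\varpi^\dagger\qquad\text{satisfies}\qquad\kappa^\dagger\mathfrak b_Q=1-L^\dagger\Pi\varpi^\dagger .$$

*Globally.* A locally finite partition of unity subordinate to such cubes gives a continuous map $\mathfrak b:E_0\to E_1$ with $\kappa^\dagger\mathfrak b=1-\mathfrak f$. On sections supported in any fixed compact set, $\mathfrak f$ is continuous and has finite rank. Also $\mathfrak f$ preserves $\kappa^\dagger E_1$.

Choose any algebraic linear right inverse $\mathfrak e:\kappa^\dagger E_1\to E_1$ of $\kappa^\dagger$, and put $\mathfrak B=\mathfrak b+\mathfrak e\mathfrak f$. This is a right inverse. It preserves bounded sets, because $\mathfrak e$ is continuous on each finite-dimensional subspace.

*The projection.* Define
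$$\Omega=T^\dagger-\mathfrak B\kappa^\dagger T^\dagger=1-\big(B^\dagger+\mathfrak B(1-\kappa^\dagger B^\dagger)\big)\kappa^\dagger .$$
The first expression shows that $\kappa^\dagger\Omega=0$. It also shows that $\Omega-T^\dagger$ is regularizing, since $\kappa^\dagger T^\dagger\equiv0$. The second expression shows that $\Omega=1$ on $Z$. It also gives the last claim, because on $Z$ the operator $\kappa^\dagger c^\pm$ agrees with $\kappa^\dagger c^\pm-c_0^\pm\kappa^\dagger\in\Psi^{-\infty}$. ∎

## 6. Existence of a Hadamard system

Assume $m_-=r$.

**Step 1: the Ward identity.** Let $\Pi_0$ be a real smoothing projection onto $\mathfrak k$. It is zero if $\Sigma$ is noncompact. Put
$$\tilde a_0=(1-\Pi_0)^\dagger a_0(1-\Pi_0),\qquad R=a_1\kappa-\kappa\tilde a_0 .$$
Then $\tilde a_0\equiv a_0$ has the same symmetries as $a_0$. The operator $R$ is smoothing and vanishes on $\mathfrak k$.

Expand $q(F,Rw)$ as in (7). Since $R=R(1-\Pi_0)$, we may replace $\psi_l$ by $(1-\Pi_0)^\dagger\psi_l$, which lies in $\mathfrak k^\perp$. By Lemma 8 and the open mapping theorem, we then have $\psi_l=\kappa^\dagger\chi_l$ with $\chi_l\to0$ in $C^\infty$. Hence
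$$q(F,Rw)=s(F,\kappa w),\qquad\text{where}\quad s(F,F')=\sum_lt_l\,q(F,\varphi_l)\,q(\chi_l,F')\tag{11}$$
is a smooth form.

Since $\kappa^\dagger\kappa=0$, we have $s(\kappa w',\kappa w)=q(\kappa w',a_1\kappa w)$. So $s$ is Hermitian on $N\times N$. By Lemma 3(b), we may replace $s$ by a Hermitian smooth form that still satisfies the first identity in (11). The left side of that identity is a real form, so we may also average $s$ with its conjugate.

Write the resulting form as $q(\cdot,S\,\cdot)$. Then $S\kappa=R$. The operator $\tilde a_1=a_1-S$ has the same symmetries as $a_1$, and
$$\tilde a_1\kappa=\kappa\tilde a_0\quad\text{exactly}.$$

**Step 2: positivity.** For $F\in Z$ and $w\in E_0$,
$$q\big(F,(\tilde a_1\pm1)\kappa w\big)=q\big(\kappa^\dagger F,(\tilde a_0\pm1)w\big)=0 .$$
Moreover $\tilde a_1\pm1=\pm2c^\pm-S$. By Proposition 6, both forms $q(\cdot,(\tilde a_1\pm1)\cdot)$ therefore satisfy the hypotheses of Lemma 3(c).

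Let $q(\cdot,S'\cdot)$ be the sum of the two corrections supplied by that lemma. Then $S'\kappa=0$. Thus $a=\tilde a_1+S'$ belongs to
$$\mathcal S=\Big\{a:\ a-a_1\text{ smoothing},\ \ a^\dagger=a,\ \ \bar a=-a,\ \ a\kappa=\kappa\tilde a_0,\ \ \ell_a^\pm\ge0\text{ on }Z\Big\},$$
where $\ell_a^\pm=\frac12q(\cdot,(a\pm1)\cdot)$.

For any $a\in\mathcal S$, define $\lambda_1^\pm$ from $a$ and $\lambda_0^\pm$ from $\tilde a_0$ by (8). Corollary 5 gives (H1)–(H3). Since $\rho_1G_1\mathcal T\subset Z$, it also gives (H5). Finally, by (3),
$$\lambda_1^\pm K=\tfrac i2U_1(a\pm1)\kappa\rho_0G_0=\tfrac i2U_1\kappa(\tilde a_0\pm1)\rho_0G_0=K\lambda_0^\pm .$$
This proves $1\Rightarrow2$ in Theorem 1. ∎

## 7. Wave packets and necessity

**Lemma 10.** *Let $\epsilon\in\{+,-\}$ and suppose $m_\epsilon>r$. Let $O\subset M$ be open and nonempty. For large $\tau$ there are $f_\tau\in\mathcal T$, supported in a fixed compact subset of $O$, such that:*

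* *(i) every $C^l$ norm of $f_\tau$ grows at most polynomially in $\tau$;*
* *(ii) $(f_\tau|iG_1f_\tau)=\epsilon1$;*
* *(iii) $wf_\tau=O(\tau^{-\infty})$ in $C^\infty(M)$ whenever $\mathrm{WF}'(w)\subset\mathcal N^-\times\mathcal N^-$.*

*Proof.* Shrink $O$ to a connected causally convex open set. It is globally hyperbolic, and its causal propagator is the restriction of $G_1$. We apply Section 2, Proposition 4 and Lemma 9 to the spacetime $O$. None of these uses the assumption $m_-=r$.

In a chart $y$ on a Cauchy surface of $O$, fix a constant covector $k\ne0$. By (1), there is a smooth compactly supported section $v(y)\in\operatorname{Ker}\gamma(\xi_+(y,k))^*$ such that $\epsilon(v|v)$ is nonnegative and not identically zero. Put
$$e_\tau=e^{i\tau k\cdot y}(v,\,i\tau|k|v),\qquad F_\tau=\Omega c^+\Omega e_\tau\in Z .$$
For each $l$, the family $\tau^le_\tau$, $\tau\geq1$, is $\mathcal E'$-bounded. So regularizing maps send $e_\tau$ to $O(\tau^{-\infty})$ in $C_c^\infty$. By Lemma 9,
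$$F_\tau=c^+\Omega e_\tau+O(\tau^{-\infty})=T^\dagger c^+T^\dagger e_\tau+O(\tau^{-\infty}).\tag{12}$$
By (5), the symbols of $T^\dagger$ and $c^+$ fix $\iota_+v$. Hence $F_\tau=e_\tau+O(\tau^{-1/2})$ in $\mathcal H^0$, and
$$q(F_\tau,F_\tau)=2\tau\int|k|(v|v)\,d\mathrm{vol}+O(1).$$
Define
$$f_\tau=|q(F_\tau,F_\tau)|^{-1/2}\,[P,\theta]U_1F_\tau,$$
extended by zero to $M$. Then (i) is clear, and (ii) follows from (2) and (4).

For (iii), choose a properly supported pseudodifferential operator $Q$ on $M$ that is microlocally $1$ near $\mathcal N^+$ and $0$ near $\mathcal N^-$. The operator $wQ$ is smoothing, and $\tau^lf_\tau$ is $\mathcal E'$-bounded for every $l$. So $wQf_\tau=O(\tau^{-\infty})$.

By Proposition 4(iii), the operator $(1-Q)[P,\theta]U_1c^+$ is smoothing. So (12) gives $(1-Q)f_\tau=O(\tau^{-\infty})$ in $C_c^\infty$. The wavefront condition makes $w:C_c^\infty\to C^\infty$ continuous, and (iii) follows. ∎

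*Proof of $3\Rightarrow1$.* Suppose $m_-\neq r$. Then $m_->r$ by (1). Lemma 10 with $\epsilon=-$ and the commutation relation give
$$0\le\omega\big(\Phi(f_\tau)\Phi(f_\tau)^*\big)=(f_\tau|wf_\tau)+(f_\tau|iG_1f_\tau)\longrightarrow-1 .$$
This is a contradiction. ∎

## 8. The Reeh–Schlieder property

Assume $m_-=r$ again. For $a\in\mathcal S$, let $\omega_a$ be the associated quasifree state. By (4), its one-particle space $\mathfrak h_a$ is the Hausdorff completion of $(Z,\ell_a^-)$. For open $O\subset M$, put
$$Z(O)=\{\rho_1G_1f:\ f\in\mathcal T,\ \operatorname{supp}f\subset O\}.$$
We use two standard facts about Fock representations; see [Ar] and [KW, Appendix A].

* If $Z(O)$ is dense in $\mathfrak h_a$, the vacuum is cyclic for the observables in $O$.
* If the real elements of $Z$ are dense in $\mathfrak h_a$, then $\omega_a$ is pure.

Give $\mathcal S$ the topology of $C^\infty$ convergence of the kernel of $a-a_1$. It is then a nonempty closed subset of a Fréchet space, and so a Baire space.

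**Proposition 11.** *Suppose $m_+>r$. For all $a$ in a dense $G_\delta$ subset of $\mathcal S$, the space $Z(O)$ is dense in $\mathfrak h_a$ for every nonempty open $O$.*

*Proof.* For a nonempty open set $O$, an element $F\in Z$ and an integer $l\geq1$, the set
$$\mathcal U(O,F,l)=\{a\in\mathcal S:\ \ell_a^-(F-F',F-F')<1/l\ \text{ for some }F'\in Z(O)\}$$
is open. We show that it is dense. The idea is to mix a tiny amount of $F$ into a high-frequency mode localized in $O$, and to put the resulting mode exactly in its vacuum.

Fix $a\in\mathcal S$. Take $f_\tau$ from Lemma 10 with $\epsilon=+$, and put $g_\tau=\rho_1G_1f_\tau\in Z(O)$. Then $q(g_\tau,g_\tau)=1$. By (8) and Lemma 10(iii),
$$(a-1)g_\tau=-2i\rho_1\lambda_1^-f_\tau=O(\tau^{-\infty})\quad\text{in }C^\infty .$$
Let $h=\nu_\tau(g_\tau-e^{-\tau}F)\in Z$, where $\nu_\tau\to1$ is chosen so that $q(h,h)=1$. Then $h$ is polynomially bounded in $C_c^\infty$, and $(a-1)h=O(\tau^{-\infty})$. By conjugation, $(a+1)\bar h=O(\tau^{-\infty})$.

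The definition of $q$ gives $q(\bar h,\bar h)=-1$ and $q(\bar h,h)=0$. Define
$$\Pi=h\,q(h,\cdot)-\bar h\,q(\bar h,\cdot),\qquad j=h\,q(h,\cdot)+\bar h\,q(\bar h,\cdot),$$
$$a_\tau=(1-\Pi)a(1-\Pi)+j .$$
Here $\Pi$ is a real $\dagger$-self-adjoint projection, $j^\dagger=j=-\bar j$, and $\Pi j=j$. Also $\Pi\kappa=j\kappa=0$, because $h,\bar h\in Z$. So $a_\tau$ has the required symmetries, $a_\tau-a$ is smoothing, and $a_\tau\kappa=\kappa\tilde a_0$.

For $X\in Z$ put $X'=(1-\Pi)X\in Z$. Then
$$\ell_{a_\tau}^+(X,X)=\ell_a^+(X',X')+|q(h,X)|^2,\qquad \ell_{a_\tau}^-(X,X)=\ell_a^-(X',X')+|q(\bar h,X)|^2 .$$
Hence $a_\tau\in\mathcal S$ and $\ell^-_{a_\tau}(h,h)=0$. Since $F-e^\tau g_\tau$ is a multiple of $h$, we conclude that $a_\tau\in\mathcal U(O,F,l)$.

It remains to show that $a_\tau\to a$. The operator
$$\Delta=a\Pi-j=\big((a-1)h\big)\,q(h,\cdot)-\big((a+1)\bar h\big)\,q(\bar h,\cdot)$$
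has kernel $O(\tau^{-\infty})$ in $C^\infty$. Expanding the definition of $a_\tau$ gives
$$a_\tau-a=\Pi\Delta-\Delta-\Delta^\dagger=O(\tau^{-\infty}).$$
So $\mathcal U(O,F,l)$ is dense.

Now let $O$ run through a countable base of $M$, and let $F$ run through a countable subset of $Z$ that is dense in the test-function topology. Such a subset exists because $Z$ is a countable union of separable metrizable spaces. Each $\ell_a^-$ is continuous, so this subset is dense in every $\mathfrak h_a$. Intersect the sets $\mathcal U(O,F,l)$ and apply Baire's theorem. ∎

## 9. Purity

We use the standard purification of a quasifree state by polar decomposition; see [Ve]. What must be shown is that it changes the two-point function only by a smooth, gauge-invariant kernel.

**Proposition 12.** *For every $a\in\mathcal S$ there is $a'\in\mathcal S$ such that $\omega_{a'}$ is pure and $\ell_{a'}^-\le\ell_a^-$ on $Z$.*

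*Proof.* Let $\mu=\ell_a^++\ell_a^-$, and let $\mathfrak h$ be the Hausdorff completion of $(Z,\mu)$. Since $\mu\pm q\ge0$, we have $q=\mu(\cdot,b\,\cdot)$ for a self-adjoint contraction $b$ on $\mathfrak h$. Complex conjugation is antiunitary on $\mathfrak h$, and $\bar b=-b$. Define on $Z$ the form
$$\delta=\mu\big(\cdot,(1-|b|)\,\cdot\big).$$
It is real, it vanishes on $Z\times N$, and $0\le\delta\le\mu\pm q=2\ell_a^\pm$.

Write $F\in Z$ as $F_++F_-$, with $F_\pm=\Omega c^\pm F\in Z$. Then
$$\delta(F,F)\le4\,\ell_a^-(F_+,F_+)+4\,\ell_a^+(F_-,F_-).\tag{13}$$
Let $F$ range over an $\mathcal E'$-bounded subset of $Z$. By Lemma 9 and $c^\mp c^\pm\equiv0$, the elements $F_\pm$ are $\mathcal E'$-bounded and the elements $c^\mp F_\pm$ are bounded in $C_c^\infty$. The form $\ell_a^\mp$ equals $\mp q(\cdot,c^\mp\cdot)$ plus a smooth form. So the right side of (13) is bounded.

The projection $\Omega$ preserves $\mathcal E'$-bounded sets. By (6) and Cauchy–Schwarz, $\delta(\Omega\,\cdot,\Omega\,\cdot)$ is therefore a smooth form on $E_1$. It equals $\delta$ on $Z$ and vanishes on $E_1\times N$. Its average with its conjugate has the same properties.

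Write this average as $q(\cdot,S\,\cdot)$, and put $a'=a-S$. Then $S\kappa=0$, and on $Z$
$$\ell_{a'}^\pm=\mu(\cdot,b_\pm\,\cdot),\qquad b_\pm=\tfrac12(|b|\pm b)\ge0 .$$
Thus $a'\in\mathcal S$ and $\ell_{a'}^-\le\ell_a^-$ on $Z$.

The map $F\mapsto b_-^{1/2}F$ identifies $\mathfrak h_{a'}$ with the spectral subspace $\{b<0\}$ of $\mathfrak h$. For $y$ in that subspace, $\bar y$ lies in $\{b>0\}$, so
$$b_-^{1/2}y=b_-^{1/2}(y+\bar y).$$
Vectors of the form $b_-^{1/2}y$ are dense in $\{b<0\}$, and $y+\bar y$ is a limit of real elements of $Z$. So the real elements of $Z$ are dense in $\mathfrak h_{a'}$, and $\omega_{a'}$ is pure. ∎

*End of the proof of Theorem 1.* Since $\mathcal S$ is nonempty, Proposition 12 gives a Hadamard system with a pure state. If $m_+>r$, apply it to an operator $a$ supplied by Proposition 11. The inequality $\ell_{a'}^-\le\ell_a^-$ shows that $Z(O)$ remains dense in $\mathfrak h_{a'}$ for every nonempty open $O$. So $\omega_{a'}$ is both pure and Reeh–Schlieder. ∎
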